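\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\spr}[2]{\left\langle #1 , #2 \right\rangle}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fC}{\mathfrak{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

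\title[Purely AC spectrum for quasi-periodic operators]{Purely absolutely
continuous spectrum for quasi-periodic Schr\"odinger operators on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{absolutely continuous spectrum, quasi-periodic Schr\"odinger
operators, Aubry duality, semi-algebraic sets}

\begin{abstract}
I show that Schr\"odinger operators on $\Z^d$ with a small analytic
quasi-periodic potential have purely absolutely continuous spectrum for every
phase, provided the frequency avoids a set of Hausdorff codimension at least
one. For every Diophantine frequency, the same holds on compact energy intervals
where the free Fermi surfaces contain no straight line.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq 1$ and a real-analytic function $f:\T^d\to\R$, where $\T=\R/\Z$.
This paper is about the operators
\be
 H_{\lambda,\alpha,x}\psi(n)=\sum_{|e|_1=1}\psi(n+e)
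 +\lambda f(x+\alpha\star n)\psi(n),\quad (\alpha\star n)_j=\alpha_jn_j,
\ee
on $\ell^2(\Z^d)$, with coupling $\lambda\in\R$, frequency $\alpha\in[0,1]^d$
and phase $x\in\T^d$. The main result is

\begin{theorem}\label{thm:main1}
There is a set $\mathcal{E}\subseteq[0,1]^d$ of Hausdorff dimension at most
$d-1$ with the following property. For each $\alpha\in[0,1]^d\setminus\mathcal{E}$
there is $\lambda_0>0$ such that $H_{\lambda,\alpha,x}$ has purely absolutely
continuous spectrum for all $|\lambda|<\lambda_0$ and all $x\in\T^d$.
\end{theorem}

Kr\"uger \cite{kr} proved that these operators have \emph{some} absolutely
continuous spectrum if $\lambda$ is small and $\alpha$ lies in a
$\lambda$-dependent set of measure at least $1-\eps$. He left open whether it is
pure, and Theorem~\ref{thm:main1} settles this. His estimate on the size of the
spectrum is retained: the spectral densities converge to the free one in $L^1$,
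so $|[-2d,2d]\setminus\sigma(H_{\lambda,\alpha,x})|\to0$ as $\lambda\to0$.

The set $\mathcal{E}$ has no larger dimension than the set of frequencies with a
rational coordinate, but it is not explicit and it depends on $f$. Under an
arithmetic condition alone, I can show

\begin{theorem}\label{thm:main2}
Let each of the numbers $\alpha_1,\dots,\alpha_d$ be Diophantine and let $\eps>0$.
There is $\lambda_0>0$ such that for all $|\lambda|<\lambda_0$ and all $x\in\T^d$,
the spectrum of $H_{\lambda,\alpha,x}$ in $\{|E|>2d-4+\eps\}$ is purely absolutely
continuous.
\end{theorem}

Both theorems are special cases of a result with any number of frequencies and
any finite range hopping. Let $W$ be a real trigonometric polynomial on $\T^d$,
$f:\T^b\to\R$ real-analytic, and $A$ a $b\times d$ matrix with entries in
$[0,1]$. Put
\be
 H_x\psi(n)=\sum_{m\in\Z^d}\widehat{W}(m)\psi(n+m)+\lambda f(x+An)\psi(n),
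 \quad x\in\T^b.
\ee
Call $A$ \emph{Diophantine} if $\dist(A^{\mathsf T}k,\Z^d)\geq c|k|^{-\tau}$ for
some $c,\tau>0$ and all $k\in\Z^b\setminus\{0\}$. A \emph{pattern} $\cA$ is the set
of all $A$ in which certain prescribed entries vanish, where each row keeps at
least one free entry. The diagonal matrices form a pattern, and so do all matrices.

\begin{theorem}\label{thm:general}
Let $I$ be a compact interval and $F_E=\{\theta\in\R^d: W(\theta)=E\}$. Assume one
of the following.
\begin{enumerate}
 \item[(i)] No $F_E$, $E\in I$, contains a line, and $A$ is Diophantine.
 \item[(ii)] No $F_E$, $E\in I$, contains a line parallel to a coordinate axis, and
  $A$ lies in a pattern $\cA$, outside a certain set of Hausdorff dimension at most
  $\dim\cA-1$ which depends only on $W,f,I,\cA$.
\end{enumerate}
Then there is $\lambda_0>0$ such that for $|\lambda|<\lambda_0$ and $x\in\T^b$, the
spectrum of $H_x$ in the interior $I^\circ$ is purely absolutely continuous. The
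density of the spectral measure of $\delta_0$ depends continuously on $(\lambda,x)$
in $L^1_{\mathrm{loc}}(I^\circ)$.
\end{theorem}

For example, no level set of
\[
 \sum_{j=1}^d3^{-j}\cos(2\pi\theta_j)\quad\text{or of}\quad
 \sum_{j=1}^d\big(2\cos(2\pi\theta_j)+\eps3^{-j}\cos(4\pi\theta_j)\big),\quad\eps\neq0,
\]
contains a line, because the terms of highest frequency along a line cannot cancel.
So for these $W$, which include arbitrarily small perturbations of the Laplacian,
the whole spectrum is purely absolutely continuous for \emph{every} Diophantine
frequency, every phase, and small coupling. I do not obtain this for the Laplacian
itself. What remains open for it is the case where $d\geq2$, $\alpha\in\mathcal{E}$
is Diophantine, and $|E|\leq2d-4+\eps$.

\bigskip

The proof uses the dual operator, but it neither constructs its eigenfunctions nor
needs its eigenvalues to be simple. The spectral measure of $H_x$ is a Fourier series
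in $x$ whose coefficients are averaged spectral measures of the dual operator. In
finite volume these have densities made of polynomially many monotone pieces. This
allows one to upgrade estimates at a fixed energy to convergence in total variation.
The principle is that of Dolzhenko's theorem \cite{do}: a function which is
approximated fast enough by rational functions is absolutely continuous.

The estimates at fixed energy come from the multi-scale scheme of Bourgain,
Goldstein and Schlag \cite{bgs,bbook}, which combines Cartan's lemma with a count
of resonant sites. In case (ii), the count is a version of Bourgain's elimination of
frequencies \cite{b07}, made uniform in $\lambda$. In case (i), I prove the estimates
along all complex algebraic curves of bounded degree and count resonances by the
method of Bombieri--Pila \cite{bp} and Pila--Wilkie \cite{pw}. A condition excluding
lines from level sets appears earlier in the work of Bourgain and Kachkovskiy
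\cite{bk} on $\Z^2$.

\bigskip

Here is how this compares with earlier work. In one dimension, purely absolutely
continuous spectrum at small coupling goes back to Eliasson \cite{e92}; see Avila and
Jitomirskaya \cite{aj} for an approach by duality, and Wang, Xu and Zhou \cite{wxz}
for certain finite range operators. Absolute continuity of the integrated density of
states in the localized regime was obtained by Goldstein and Schlag \cite{gs} and by
Wang, Xu, You and Zhou \cite{wxyz}, for operators with a one-dimensional phase.

In higher dimensions, Bourgain \cite{bbook,b07} obtained extended states. Karpeshina,
Parnovski and Shterenberg \cite{kps} proved that on $\R^d$, for generic frequencies,
the absolutely continuous spectrum contains a semi-axis. These results and \cite{kr}
do not exclude singular continuous spectrum. I know of no earlier result that does so
for general analytic $f$ when $d\geq2$.

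On the dual side, Jitomirskaya, Liu and Shi \cite{jls} extended \cite{b07} to long
range hopping and any number of frequencies. They refer to a proof of absolutely
continuous spectrum by Bourgain, Jitomirskaya and Parnovski, which I have not seen.
The frequency sets in \cite{b07,jls} are not arithmetic. Cao, Shi and Zhang \cite{csz}
treat all Diophantine frequencies when the phase is one-dimensional.

\section{Strategy of the proof}

We write $e(t)=\E^{2\pi\I t}$, $\omega=A^{\mathsf T}$, $|\cdot|$ for the maximum norm
of real vectors, and $\Lambda_r=\{k\in\Z^b:|k|\leq r\}$. Balls and diameters in $\C^d$
are Euclidean. Constants $c,C>0$ never depend on $\lambda$, the energy, the phases or
the scale, and all scales are assumed large. If $W$ does not depend on $\theta_1$, then
(i) or (ii) forces $I\cap W(\T^d)=\emptyset$ and Theorem~\ref{thm:general} is trivial.
So we assume that it does.

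The dual operator acts on $\ell^2(\Z^b)$ by
\be
 \Hh_\theta\psi(k)=W(\theta+\omega k)\psi(k)+\lambda T\psi(k),\quad
 T\psi(k)=\sum_{m\in\Z^b}\hat f(k-m)\psi(m),
\ee
where $|\hat f(k)|\leq C\E^{-c|k|}$. We allow $\theta\in\C^d$. Throughout,
$|\lambda|\leq1$, $z\in I+\I[-1,1]$, and $D_\theta=\Hh_\theta-z$. In place of Green's
functions of boxes, we use a local a priori inequality.

\begin{definition}
Let $g_N(\theta)$ be the least constant such that for all $\psi\in\ell^2(\Z^b)$
\be\label{eq:defg}
 |\psi(0)|^2\leq g_N(\theta)\Big(\E^{N}\sum_{k\in\Lambda_N}|D_\theta\psi(k)|^2
 +N^{-b-1}\sum_{k\in\Z^b}\E^{-2|k|/N}|\psi(k)|^2\Big).
\ee
A site $k$ is $N$-regular for $\theta$ if $g_N(\theta+\omega k)\leq8$. We put
\[
 \cS_N=\{\theta\in\C^d:|\im\theta|\leq1/N\},\quad
 \cR_N=\{\theta\in\cS_N:g_N(\theta)>1\}.
\]
\end{definition}

A \emph{curve} is a complex algebraic subset of $\C^d$ of pure dimension one. In case
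(i), let $\fC$ be the family of curves of degree at most $q$, where $q=q(b,d)$ is chosen
in Section~\ref{sec:dioph}. In case (ii), let $\fC$ be the family of complex lines
parallel to a coordinate axis. Both families are translation invariant.

\begin{definition}
Given $\sigma\in(0,1/5]$, we call $\cR_N$ thin if every path in $\cR_N$ which lies on a
curve from $\fC$ has diameter at most $\E^{-N^\sigma}$.
\end{definition}

The next theorem is the large deviation estimate. It is proved in
Sections~\ref{sec:msa}--\ref{sec:elim}.

\begin{theorem}\label{thm:ldt}
Under (i) or (ii) of Theorem~\ref{thm:general}, there are $\sigma,N_0,\lambda_0$ such
that $\cR_N$ is thin for all $N\geq N_0$, $|\lambda|<\lambda_0$ and $z\in I+\I[-1,1]$.
\end{theorem}

The passage to the spectral measures, carried out in Section~\ref{sec:ac}, needs no
further assumption on the frequency.

\begin{proposition}\label{prop:ac}
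The conclusion of Theorem~\ref{thm:ldt} implies the conclusion of
Theorem~\ref{thm:general}.
\end{proposition}

These two statements prove Theorem~\ref{thm:general}.

\begin{proof}[Proof of Theorems~\ref{thm:main1} and \ref{thm:main2}]
Take $W(\theta)=\sum_j2\cos(2\pi\theta_j)$, $b=d$, $A$ diagonal, and
$|\lambda|\,\|f\|_\infty<1$. Then (ii) applies with $I=[-2d-1,2d+1]$, which gives
Theorem~\ref{thm:main1}. Suppose $W=E$ on a line with direction $v$. At least two
coordinates of $v$ are nonzero, and the corresponding cosines have mean zero along the
line. Hence $d\geq2$ and $|E|\leq2d-4$. So (i) applies with
$I=\pm[2d-4+\eps,2d+1]$, which gives Theorem~\ref{thm:main2}.
\end{proof}

\section{Understanding regular sites}

A semi-algebraic set has \emph{degree at most $B$}, $B\geq2$, if it is a Boolean
combination of polynomial inequalities whose degrees add up to at most $B$. The degree
of a map is that of its graph. The number of variables will always be bounded. We use
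three standard facts.
\begin{enumerate}
\item[(S1)] A set defined from sets of degree $\leq B$ by a first order formula of bounded
 length has degree $\leq B^C$. A set of degree $\leq B$ has at most $B^C$ connected
 components, each path connected, and decomposes into $B^C$ cells of class $C^1$ and
 degree $\leq B^C$. A semi-algebraic family of nonempty sets has a selection of degree
 $\leq B^C$. A semi-algebraic map on a subset of $\R^n$ is $C^1$ off a set of dimension
 $<n$ and degree $\leq B^C$. See \cite{bpr}.
\item[(S2)] A subset of $[-1,1]^n$ of dimension $\leq s$ and degree $\leq B$ is covered by
 the images of $C_rB^C$ maps $(0,1)^s\to\R^n$ whose derivatives of order $\leq r$ are
 bounded by $C_r$. This is the Yomdin--Gromov lemma in the form \cite[Theorem~1]{bn}.
\item[(S3)] Let $Y\subseteq[0,1]^n$ have degree $\leq B$. If $Y$ contains no cube of side
 $s\leq1$, it lies within $s$ of $\partial Y$ and is covered by $B^Cs^{1-n}$ cubes of side
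 $s$. The $s$-neighborhood of $\partial Y$ contains no cube of side $B^Cs$. If a cube of
 side $s$ is covered by boundedly many sets of degree $\leq B$, one of them contains a cube
 of side $s/B^C$. All this follows from (S2), applied to rescaled pieces of the boundaries.
\end{enumerate}

\begin{lemma}\label{lem:stable}
If each number $W(\theta+\omega k)$, $k\in\Lambda_N$, is changed by at most $\E^{-N}$, then
$g_N(\theta)$ changes by a factor of at most $2$.
\end{lemma}

\begin{proof}
Let $Q$ be the bracket in \eqref{eq:defg}. Then $Q^{1/2}$ changes by at most
$\E^{-N/2}\|\chi_{\Lambda_N}\psi\|\leq\E^{1-N/2}N^{(b+1)/2}Q^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:semialg}
There is $X_N\subseteq\{\theta\in\cS_N:\re\theta\in[0,1]^d\}$, semi-algebraic of degree
$\leq N^C$ jointly in $(A,\lambda,z,\theta)$, such that
\[
 \{\theta\in\cS_N:g_N(\theta)>4\}\subseteq X_N+\Z^d\subseteq\cR_N.
\]
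\end{lemma}

\begin{proof}
Let $w(k)=N^{-b-1}\E^{-2|k|/N}$ and $F=\E^{N/2}\chi_{\Lambda_N}D_\theta w^{-1/2}$. This is
a bounded operator $\ell^2(\Z^b)\to\ell^2(\Lambda_N)$, as $\hat f$ decays exponentially.
Substituting $\psi=w^{-1/2}\varphi$ in \eqref{eq:defg}, we find
\[
 N^{-b-1}g_N(\theta)=\spr{\delta_0}{(1+F^*F)^{-1}\delta_0}
 =1-\spr{F\delta_0}{(1+FF^*)^{-1}F\delta_0}.
\]
By Cramer's rule, this is a rational function of degree $\leq CN^b$ in $\lambda$ and the
real and imaginary parts of $W(\theta+\omega k)-z$, $k\in\Lambda_N$. Replace $W$ by its
Taylor polynomial of degree $N^2$, which is accurate to $\E^{-N}$ on the ball of radius
$CN$, and call the result $\tilde g_N$. By Lemma~\ref{lem:stable}, the condition
$\tilde g_N>2$ defines a set $X_N$ as required.
\end{proof}

\begin{lemma}\label{lem:weight}
Let $G$ be a set of sites which are $N$-regular for $\theta$, and let
$\phi:\Z^b\to(-\infty,0]$ be $\frac1N$-Lipschitz. Then for all $\psi\in\ell^2(\Z^b)$
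\[
 \sum_k\E^{\phi(k)}|\psi(k)|^2\leq
 \E^{2N}\sum_{k\in G+\Lambda_N}\E^{\phi(k)}|D_\theta\psi(k)|^2
 +2\sum_{k\notin G}\E^{\phi(k)}|\psi(k)|^2.
\]
\end{lemma}

\begin{proof}
For $k\in G$, apply \eqref{eq:defg} to $\psi(\cdot+k)$ at the phase $\theta+\omega k$.
Multiply by $\E^{\phi(k)}\leq\E^{\phi(m)+|m-k|/N}$ and sum over $k$. As
$\sum_k\E^{-|k|/N}\leq CN^b$, we get
\[
 \sum_{G}\E^{\phi}|\psi|^2\leq CN^b\E^N\sum_{G+\Lambda_N}\E^{\phi}|D_\theta\psi|^2
 +\frac CN\sum_{\Z^b}\E^{\phi}|\psi|^2.
\]
Add the sum over $k\notin G$ to both sides and absorb the last term.
\end{proof}

\begin{lemma}\label{lem:cutoff}
Assume that all $k$ with $||k|-r|<w$ are $N$-regular for $\theta$, and let
$\chi=\chi_{\Lambda_r}$. Then
\[
 \|[T,\chi]\psi\|^2\leq C\E^{2N}\sum_{||k|-r|<w+N}|D_\theta\psi(k)|^2
 +C\E^{-\frac{w}{2N}}\sum_k\E^{-\frac{||k|-r|}{2N}}|\psi(k)|^2.
\]
\end{lemma}

\begin{proof}
The $(m,k)$ entry of $[T,\chi]$ is at most $|\hat f(m-k)|$ in modulus and vanishes unless
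$|m-k|\geq||k|-r|$. By Young's inequality, $\|[T,\chi]\psi\|^2\leq C\sum\E^\phi|\psi|^2$
with $\phi(k)=-||k|-r|/N$. Now use Lemma~\ref{lem:weight}.
\end{proof}

\section{Convergence of the densities: Proof of Proposition~\ref{prop:ac}}
\label{sec:ac}

In this section $\theta=(t,\theta')\in\T\times\T^{d-1}$ is real. By
Lemma~\ref{lem:semialg} and (S1), thinness implies that for all $z$ and $\theta'$
\be\label{eq:meas}
 |\{t\in\T:g_N(t,\theta')>4\}|\leq N^C\E^{-N^\sigma}.
\ee
Let $\Hh^R_\theta$ be the restriction of $\Hh_\theta$ to $\ell^2(\Lambda_R)$. Define complex
measures of total variation at most $1$ by
\[
 \int g\,d\nu_k=\int_{\T^d}\spr{\delta_k}{g(\Hh_\theta)\delta_0}d\theta,\quad
 \int g\,d\nu_k^R=\int_{\T^d}\spr{\delta_k}{g(\Hh^R_\theta)\delta_0}d\theta.
\]
Then $\nu_k^R=0$ for $|k|>R$, and $\nu_k^R\to\nu_k$ weakly as $R\to\infty$. Let $\mu_x$ be
the spectral measure of $H_x$ and $\delta_0$.

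\begin{lemma}\label{lem:duality}
For continuous $g$, the function $x\mapsto\int g\,d\mu_x$ is continuous, and its $k$th
Fourier coefficient is $\int g\,d\nu_k$.
\end{lemma}

\begin{proof}
By uniform approximation, we may take $g$ to be a polynomial. Define
$U_\theta:\ell^1(\Z^b)\to\ell^\infty(\Z^d)$ by
$U_\theta\psi(n)=\sum_k\psi(k)e(k\cdot x)e(n\cdot(\theta+\omega k))$. Then
$H_xU_\theta=U_\theta\Hh_\theta$ and $\int U_\theta\delta_0\,d\theta=\delta_0$. Hence
\[
 (g(H_x)\delta_0)(0)=\int_{\T^d}(U_\theta g(\Hh_\theta)\delta_0)(0)\,d\theta
 =\sum_ke(k\cdot x)\int g\,d\nu_k,
\]
and the sum converges absolutely.
\end{proof}

For the next two lemmas, let $R$ be large, $R'\in\{R,2R\}$, and $h=\exp(-R^{\sigma/4})$.

\begin{lemma}\label{lem:resolv}
For $E\in I$ and $z=E\pm\I h$, we have
\[
 \int_{\T^d}\|(\Hh_\theta-z)^{-1}\delta_0-(\Hh^{R'}_\theta-z)^{-1}\delta_0\|\,d\theta\leq h.
\]
\end{lemma}

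\begin{proof}
Let $\psi=(\Hh_\theta-z)^{-1}\delta_0$ and $\chi=\chi_{\Lambda_{R'}}$. We have
$D_\theta\chi\psi=\delta_0+\lambda[T,\chi]\psi$, and the same identity can be restricted to
$\Lambda_{R'}$. So both vectors in the integrand are within $h^{-1}\|[T,\chi]\psi\|$ of
$\chi\psi$. Let $N=\lfloor R^{1/2}\rfloor$. If all sites of $\Lambda_{3R}$ are $N$-regular,
Lemma~\ref{lem:cutoff} with $r=R'$ and $w=R/2$ gives
$\|[T,\chi]\psi\|\leq Ch^{-1}\E^{-R/(8N)}$. By \eqref{eq:meas}, the remaining $\theta$ have
measure at most $R^C\E^{-N^\sigma}$, and there the integrand is at most $2/h$.
\end{proof}

\begin{lemma}\label{lem:wegner}
For every $\theta'$ and every interval $J\subseteq I$ with $|J|\leq h^{1/2}$, we have
\[
 \int_\T\|\chi_J(\Hh^{R'}_{(t,\theta')})\delta_0\|\,dt\leq\exp(-R^{\sigma^2/5}).
\]
\end{lemma}

\begin{proof}
Take $z\in J$ and $N=\lfloor R^{\sigma/4}/4\rfloor$, so that $|J|\leq\E^{-2N}$. The vector
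$\psi=\chi_J(\Hh^{R'}_\theta)\delta_0$ satisfies $\psi(0)=\|\psi\|^2\leq1$ and
$\|\chi_{\Lambda_{R'}}D_\theta\psi\|\leq\E^{-2N}$. If all sites of $G=\Lambda_{N^2}$ are
$N$-regular, Lemma~\ref{lem:weight} with $\phi(k)=-|k|/N$ gives
$\|\psi\|^4\leq3\E^{-N}$. The remaining $t$ have measure at most $N^C\E^{-N^\sigma}$.
\end{proof}

Call $\rho\geq0$ a \emph{monotone piece} if it is monotone on some interval and zero outside
of it. Its superlevel sets are intervals with a common endpoint, so the layer cake formula
gives
\be\label{eq:shift}
 \|\rho(\cdot+u)-\rho\|_{L^1(\R)}\leq2\sup_{|J|\leq|u|}\int_J\rho,
\ee
where $J$ ranges over intervals.

\begin{lemma}\label{lem:pieces}
Let $k\in\Lambda_R$ and $M_t=\Hh^R_{(t,\theta')}$. For almost every $\theta'$, the measure
$J\mapsto\int_\T\spr{\delta_k}{\chi_J(M_t)\delta_0}dt$ has a density $\sum_i\zeta_i\rho_i$
with at most $R^C$ terms, where $\zeta_i\in\{\pm1,\pm\I\}$ and the $\rho_i$ are monotone
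pieces satisfying
\be\label{eq:piecemass}
 \int_J\rho_i\leq\int_\T\|\chi_J(M_t)\delta_0\|\,dt.
\ee
\end{lemma}

\begin{proof}
The top coefficient of the trigonometric polynomial $t\mapsto\det(M_t-E)$ is a product of
translates of the top coefficient of $t\mapsto W(t,\theta')$, times a phase. For almost every
$\theta'$ it is nonzero, and then the determinant vanishes identically in $t$ for no $E\in\C$.

Put $s=\tan(\pi t)$. The entries of $M_t$ are rational in $s$, with denominators dividing a
fixed power of $1+s^2$. Let $p(s,E)$ be the product of those distinct irreducible real factors
of the numerator of $\det(M_t-E)$ which involve $E$. It has degree $\leq R^C$, and each factor
also involves $s$. So $p$ is coprime to $\partial_sp$ and to $\partial_Ep$. By B\'ezout's theorem,
after removing $R^C$ values of $s$, the distinct eigenvalues of $M_t$ are simple roots of
$p(s,\cdot)$ and are strictly monotone analytic functions of $s$ on each remaining interval.

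The spectral projection belonging to a root $E$ is $p_E(M_t)/\partial_Ep(s,E)$, where
$p_E(\zeta)=(p(s,\zeta)-p(s,E))/(\zeta-E)$. Its $(k,0)$ entry is thus $a(s,E)/\partial_Ep(s,E)$,
with $a$ rational of degree $\leq R^C$ and finite for real $s$. Changing variables from $t$ to
$E$, we see that an eigenvalue branch contributes the density
\[
 \pm\frac{a(s,E)}{\pi(1+s^2)\,\partial_sp(s,E)},
\]
with a constant sign. The real and imaginary parts of this function, and their derivatives along
$\{p=0\}$, are rational of degree $\leq R^C$. On each irreducible factor of $p$, each of them
either vanishes identically or has at most $R^C$ zeros. Removing the corresponding $s$ as well
splits the branches into $R^C$ arcs on which both parts are monotone and of one sign. These give
the $\rho_i$. Finally, \eqref{eq:piecemass} holds because a spectral projection $P$ of an
eigenvalue in $J$ satisfies $|\spr{\delta_k}{P\delta_0}|\leq\|\chi_J(M_t)\delta_0\|$.
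\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ac}]
Let $I'$ be an open interval with closure in $I^\circ$, and write $\|\cdot\|_{I'}$ for the total
variation on $I'$. By Lemma~\ref{lem:pieces}, the $\nu_k^R$ are absolutely continuous. Let
$P_h(u)=\frac{h}{\pi(u^2+h^2)}$.

For $|u|\leq h^{1/2}$, apply \eqref{eq:shift} to the monotone pieces $\chi_I\rho_i$, bound the right
side by \eqref{eq:piecemass} and Lemma~\ref{lem:wegner}, and integrate over $\theta'$. This shows that
$\nu_k^{R'}$ differs from its translate by $u$ by at most $R^C\exp(-R^{\sigma^2/5})$ on $I'$. The mass
of $P_h$ on $|u|>h^{1/2}$ is at most $h^{1/2}$. Hence
\be\label{eq:smooth}
 \|\nu_k^{R'}-\nu_k^{R'}*P_h\|_{I'}\leq R^C\exp(-R^{\sigma^2/5})+2h^{1/2}.
\ee
Next, $2\pi\I\,(\nu*P_h)(E)$ is the difference of the Stieltjes transforms of $\nu$ at $E\pm\I h$. So
Lemma~\ref{lem:resolv} gives $\|(\nu_k^{2R}-\nu_k^R)*P_h\|_{I'}\leq Ch$. Together,
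\[
 \|\nu_k^{2R}-\nu_k^R\|_{I'}\leq\exp(-R^{\sigma^2/6})
\]
for all $k$ and all large $R$. Summing over dyadic scales, we find that $\nu_k$ is absolutely
continuous on $I'$ and that
\be\label{eq:rate}
 \|\nu_k-\nu_k^R\|_{I'}\leq2\exp(-R^{\sigma^2/6}).
\ee
Taking $R=|k|-1$ shows that $\sum_k\|\nu_k\|_{I'}<\infty$. For $g\in C_c(I')$, the Fourier series in
Lemma~\ref{lem:duality} therefore converges absolutely. As the function it represents is continuous,
\[
 \mu_x=\sum_{k\in\Z^b}e(k\cdot x)\,\nu_k\quad\text{on $I'$, for every $x\in\T^b$.}
\]
So $\mu_x$ is absolutely continuous on $I'$. The spectral measure of $\delta_n$ is $\mu_{x+An}$, so
$H_x$ has no singular spectrum in $I^\circ$.

By \eqref{eq:smooth} and \eqref{eq:rate}, the functions $\sum_{|k|\leq R}e(k\cdot x)\,\nu_k^R*P_h$ converge
to the density of $\mu_x$ in $L^1(I')$, uniformly in $(\lambda,x)$. They are continuous in $(\lambda,x)$,
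which gives the last claim.
\end{proof}

\section{Control on the resonant phases: Proof of Theorem~\ref{thm:ldt}}
\label{sec:msa}

We argue by induction on the scale. It starts from the following statement, which is proved in
Section~\ref{sec:init}.

\begin{proposition}\label{prop:init}
Let $\sigma\in(0,1/5]$. For each large $N$ there is $\lambda_N>0$ such that $\cR_N$ is thin for
$|\lambda|<\lambda_N$ and all $z$.
\end{proposition}

The frequency enters only through the next statement, which is proved in Sections~\ref{sec:dioph} and
\ref{sec:elim}.

\begin{proposition}\label{prop:count}
Under (i) or (ii), there are $\gamma\in(0,1]$, $\kappa\geq150/\gamma^2$ and $N_0$ such that the following
holds with $\sigma=\gamma/5$, for all $N\geq N_0$ and all $\lambda,z$. If $\cR_N$ is thin, then for each
$\theta\in\cS_N$ there is $\ell\in[N^{\gamma\kappa},N^\kappa]$ with
\[
 \#\{k\in\Lambda_\ell:g_N(\theta+\omega k)>4\}\leq\ell^{1/10}.
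\]
\end{proposition}

We also need Cartan's estimate on curves, with constants depending only on the degree.

\begin{lemma}\label{lem:cartan}
There is $c=c(q,d)>0$ with the following property. Let $\cC$ be a curve of degree $\leq q$ and $\B$ the ball
of radius $\delta$ about $\theta_0$. Let $u\leq0$ be plurisubharmonic on $\B$ with $\E^u$ continuous, and
let $S,S_0>0$. Assume that $\cC\cap\B\cap\{u<-S_0\}$ is covered by sets whose diameters add up to at most
$c\delta$. Then each path in $\cC\cap\B\cap\{u\leq-S\}$ starting at $\theta_0$ has diameter at most
$c^{-1}\delta\exp(-cS/S_0)$.
\end{lemma}

\begin{proof}
Take $\theta_0=0$ and $\delta=1$, and let $c_1>0$ be small. Let $\rho$ be the smaller of $c_1/2$ and the
maximum of $\|\theta\|$ on the path; we may assume $\rho>0$. Stop the path at the first point $\theta_*$ with
$\|\theta_*\|=\rho$.

The set $\Sigma=\cC\cap\{\|\theta\|=1/2\}$ is semi-algebraic of bounded degree and dimension $\leq1$. By (S2) it
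is covered by $C/c_1$ balls of radius $c_1$ centered on $\Sigma$. A random complex linear form $t$ of norm one
satisfies $|t(\theta)|\leq\eps\|\theta\|$ with probability at most $d\eps^2$. So for small $c_1$ we can choose $t$
with $|t|>c_1$ on $\Sigma$ and $|t(\theta_*)|\geq c_1\rho$. Then
\[
 t:\{\theta\in\cC:\|\theta\|<1/2,\ |t(\theta)|<c_1\}\to\{|\zeta|<c_1\}
\]
is proper, hence a branched covering with at most $q$ sheets. The sum $v(\zeta)$ of $u$ over the fiber of $\zeta$,
with multiplicities, is subharmonic and $\leq0$. If $c<c_1/2$, the covering assumption provides a point
$|\zeta_0|<c_1/2$ with $v(\zeta_0)\geq-qS_0$. By Cartan's estimate \cite[Lecture~11]{le}, the set
$\{|\zeta|\leq c_1/2:v(\zeta)\leq-S\}$ is covered by discs whose radii add up to at most $C\exp(-c'S/S_0)$. It
contains the image of the stopped path, which is connected and has diameter $\geq c_1\rho$. Hence
$\rho\leq C\exp(-c'S/S_0)$. This is the claim if $\rho<c_1/2$. Otherwise $S/S_0\leq C$, and the claim is trivial
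for small $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ldt}]
Take $\gamma,\kappa,\sigma$ from Proposition~\ref{prop:count} and enlarge $N_0$ as needed.
Proposition~\ref{prop:init} gives $\lambda_0$ such that the claim holds at all scales in $[N_0,N_0^\kappa]$. Let
$L>N_0^\kappa$ and
\[
 N=\lfloor L^{1/\kappa}\rfloor,\quad N_1=\lceil N^{2/\sigma}\rceil.
\]
By induction, $\cR_N$ and $\cR_{N_1}$ are thin. Let $\Gamma$ be a path in $\cR_L\cap\cC$, $\cC\in\fC$, starting at
$\theta_0$. Let $\B\subseteq\cS_{N_1}$ be the ball of radius $\delta=\E^{-2N}$ about $\theta_0$. Choose $\ell$ for
$\theta_0$ by Proposition~\ref{prop:count} and put $M=\lfloor\ell^{1/10}\rfloor$. Then $N\leq N_1\leq\ell^{1/10}$ and
$(L/2)^\gamma\leq\ell\leq L$. By Lemma~\ref{lem:stable}, all but at most $M$ sites of $\Lambda_\ell$ are $N$-regular for
every $\theta\in\B$.

Let $s_1(\theta)\leq\dots\leq s_n(\theta)$, $n=\#\Lambda_\ell$, be the singular values of
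$D_\theta:\ell^2(\Lambda_\ell)\to\ell^2(\Z^b)$.

\smallskip
\emph{Step 1: if $\theta\in\B$ and $s_1(\theta)\geq\exp(-\ell^{1/2})$, then $g_L(\theta)\leq1$.}
Let $w=\ell^{4/5}$. For one of the radii $r=2jw$, $1\leq j\leq M+1$, all sites with $||k|-r|<w$ are $N$-regular. Note
that $r+w+N\leq\ell$. With $\chi=\chi_{\Lambda_r}$, we have
\[
 |\psi(0)|\leq\|\chi\psi\|\leq\exp(\ell^{1/2})\big(\|\chi D_\theta\psi\|+\|[T,\chi]\psi\|\big).
\]
Apply Lemma~\ref{lem:cutoff} and use $\E^{-||k|-r|/(2N)}\leq\E^2\E^{-2|k|/L}$. This gives
\[
 |\psi(0)|^2\leq C\E^{2\ell^{1/2}+2N}\sum_{k\in\Lambda_L}|D_\theta\psi(k)|^2
 +C\E^{2\ell^{1/2}-\frac{w}{2N}}\sum_k\E^{-2|k|/L}|\psi(k)|^2.
\]
Since $w/N\geq\ell^{7/10}$, the two coefficients are at most $\E^L$ and $L^{-b-1}$.

\smallskip
\emph{Step 2: a plurisubharmonic function comparable to $\log s_1$.}
Lemma~\ref{lem:weight} with $\phi=0$ shows that $\|D_\theta\psi\|\geq\E^{-N}\|\psi\|$ if $\psi$ is supported on
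$N$-regular sites. So $s_{M+1}\geq\E^{-N}$ on $\B$. Since $\|D_\theta-D_{\theta_0}\|\leq C\E^{-2N}$ and $n\leq N^C$,
\[
 \sum_{i>M}|\log s_i(\theta)-\log s_i(\theta_0)|\leq1,\quad\theta\in\B.
\]
Choose $C_1\geq1$ with $\log s_n\leq C_1-1$ and define
\[
 u(\theta)=\sum_{i=1}^n\log s_i(\theta)-\sum_{i>M}\log s_i(\theta_0)-C_1M.
\]
The first sum equals $\log\|\bigwedge_{k\in\Lambda_\ell}D_\theta\delta_k\|$, so $u$ is plurisubharmonic. Moreover
\[
 M\log s_1-2C_1M\leq u\leq\min(0,\log s_1)\quad\text{on }\B.
\]
By Step 1, $u\leq-\ell^{1/2}$ on $\Gamma\cap\B$.

\smallskip
\emph{Step 3: Cartan's estimate.}
Apply thinness of $\cR_{N_1}$ to the curves $\cC+\omega k-m$, $k\in\Lambda_\ell$, $m\in\Z^d$. By Lemma~\ref{lem:semialg}
and (S1), the set of $\theta\in\cC\cap\B$ for which some site of $\Lambda_\ell$ is not $N_1$-regular is covered by $L^C$
sets of diameter at most $\E^{-N^2}$. These diameters add up to $o(\delta)$. At all other points of $\cC\cap\B$,
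Lemma~\ref{lem:weight} gives $s_1\geq\E^{-N_1}$, and hence $u\geq-C\ell^{1/5}$.

By Lemma~\ref{lem:cartan}, each initial segment of $\Gamma$ inside $\B$ has diameter at most $C\delta\exp(-c\ell^{3/10})$.
So $\Gamma$ never leaves $\B$. As $\ell\geq(L/2)^\gamma$ and $\sigma=\gamma/5$, its diameter is at most $\E^{-L^\sigma}$.
\end{proof}

\section{Proof of the initial condition}\label{sec:init}

\begin{lemma}\label{lem:nocurve}
There is $y_0\in(0,1)$ such that $W-z$ does not vanish identically on any irreducible curve (in case (ii): on any line
from $\fC$) which meets $\{|\im\theta|\leq y_0\}$, for any $z$ with $\re z\in I$.
\end{lemma}

\begin{proof}
Let $\cC$ be an irreducible curve and $K$ its function field. We recall why $e(h_1),\dots,e(h_n)$ are linearly independent
over $K$ if $h_i\in K$ and the differences $h_i-h_j$, $i\neq j$, are not constant. Divide a shortest relation by its first
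term and differentiate. The new relation is shorter, so all its coefficients vanish, and this gives $e(h_2-h_1)\in K$. But
$e(h_2-h_1)$ has an essential singularity at a pole of $h_2-h_1$.

Now let $W=z$ on $\cC$. For $m,m'\in\{0\}\cup\operatorname{supp}\widehat W$, write $m\sim m'$ if $(m-m')\cdot\theta$ is
constant on $\cC$. By the above, the part of $W-z$ belonging to each equivalence class vanishes on $\cC$. The differences
of equivalent vectors do not span $\R^d$, so there is a real $v\neq0$ orthogonal to them, which we choose depending only on
the relation $\sim$. Then $W=z$ on $\theta+\C v$ for each $\theta\in\cC$. In case (ii) this holds directly, with $v$ a
coordinate vector.

There are finitely many such $v$. If the lemma failed for every $y_0$, then by periodicity and compactness $W$ would be equal
to some $E\in I$ on a real line with one of these directions. This contradicts the hypothesis.
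\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:init}]
Let $\B$ be a ball of radius $y_0/2$ about a point $\theta_0$ with $|\im\theta_0|\leq y_0/2$, and let $c$ be as in
Lemma~\ref{lem:cartan}. We claim that there is $\eps_0>0$, independent of $\theta_0$, $z$ and $\cC\in\fC$, such that
$\cC\cap\B\cap\{|W-z|<\eps_0\}$ is covered by sets whose diameters add up to at most $cy_0/2$.

Otherwise there are counterexamples $(\cC_j,\B_j,z_j)$ with $\eps_0=1/j$. By periodicity we may assume $\B_j\to\B$ and
$z_j\to z$. On $\cC_j$, each pair of coordinates satisfies a nonzero polynomial relation of bounded degree. Normalizing these
polynomials and passing to a subsequence, we find an algebraic set $\cC_\infty$ of dimension $\leq1$ containing all limit points
of the $\cC_j$. In case (ii) we can take it in $\fC$. By Lemma~\ref{lem:nocurve}, $\cC_\infty\cap\overline\B\cap\{W=z\}$ is finite.
For large $j$, the sets in question lie in arbitrarily small balls about these points, which is a contradiction.

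Now apply Lemma~\ref{lem:cartan} to $u=\log(|W-z|/C)$. It shows that a path in $\cS_N\cap\cC$ on which $|W-z|<2\E^{-N/2}$ has
diameter at most $C\E^{-cN}\leq\E^{-N^\sigma}$. On the other hand, if $|W(\theta)-z|\geq2\E^{-N/2}$, then
\[
 |\psi(0)|^2\leq\E^N|D_\theta\psi(0)|^2+C\E^N\lambda^2\sum_k\E^{-2|k|/N}|\psi(k)|^2.
\]
So $g_N(\theta)\leq1$ as soon as $C\E^N\lambda^2\leq N^{-b-1}$.
\end{proof}

\section{Counting resonances: Proof of Proposition~\ref{prop:count} in case (i)}
\label{sec:dioph}

The first lemma is the basic step of \cite{bp,pw}, for points close to a hypersurface. The use of the box principle in place
of a determinant follows Wilkie \cite{wi}; see Habegger \cite{ha} for counting points near definable sets.

\begin{lemma}\label{lem:hyper}
For $s\geq1$ and $\eps>0$ there are $q_s,K_s,C$ such that the following holds for $L\geq C$. If $Y\subseteq[-L,L]^s$ has degree
$\leq B$ and contains no cube of side $L^{-K_s}$, then $Y\cap\Z^s$ lies in the union of $B^CL^\eps$ real algebraic hypersurfaces of
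degree $\leq q_s$.
\end{lemma}

\begin{proof}
Write $K_s=2q_s+1$ and $r=\lceil sK_s/\eps\rceil$. Let $n_1=\binom{q_s+s}{s}$ and $n_2=\binom{r+s-2}{s-1}$. As $n_2=O(q_s^{s-1})$, we
can fix $q_s$ so large that $n_1>2n_2$.

Each point of $Y$ is within $L^{-K_s}$ of $\partial Y$. Cover $L^{-1}\partial Y$ by maps $\varphi$ on $(0,1)^{s-1}$ as in (S2), and cut
their domains into cubes of side at most $\delta=L^{-K_s/r}$. This gives at most $B^CL^\eps$ cubes. Fix one of them.

Let $Q=\lceil L^{q_s}\rceil$. There are $Q^{n_1}$ polynomials $P$ of degree $\leq q_s$ with coefficients in $\{1,\dots,Q\}$. The $n_2$ Taylor
coefficients of order $<r$ of $P(L\varphi)$ at the center of the cube are bounded by $CQ^2$. As $n_1>2n_2$, two polynomials give
coefficients differing by at most $1/(4n_2)$. Their difference $P$ is a nonzero integer polynomial with
$|P(L\varphi)|\leq\frac14+CQ^2\delta^r\leq\frac12$ on the cube. At a point within $L^{-K_s}$ of the image of the cube, we thus have
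$|P|\leq\frac12+CQ^2L^{-K_s}<1$. If the point is integral, $P$ vanishes there.
\end{proof}

We apply this to the preimage of the resonant set under $(k,m)\mapsto\theta+\omega k-m$. That preimage contains the fibers of this
map, but these do no harm, because we only count images.

\begin{lemma}\label{lem:pw}
For $r,d\geq1$ and $\eps>0$ there are $q,K,C$ such that the following holds for $L\geq C$, $\eta>0$ and every affine map
$\pi:\R^r\to\R^d$. Let $X\subseteq\R^d$ have degree $\leq B$, and assume that each path in $X$ lying on a curve of degree $\leq q$ has
diameter $\leq\eta$. Then $X\cap\pi(\Z^r\cap[-L,L]^r)$ is covered by $B^CL^\eps$ sets of diameter $\leq L^K\eta$.
\end{lemma}

\begin{proof}
Here ``bounded'' means bounded in terms of $r,d,\eps$. Let $V\subseteq[-L,L]^r$ be semi-algebraic of bounded degree and dimension $s\geq1$.
We claim that $\Z^r\cap V\cap\pi^{-1}(X)$ is covered by
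\begin{itemize}
 \item $B^CL^{\eps/r}$ semi-algebraic sets of bounded degree and dimension $<s$, and
 \item boundedly many sets whose images under $\pi$ have diameter $\leq L^K\eta$.
\end{itemize}
The lemma follows by applying this $r$ times, starting from $V=[-L,L]^r$, since sets of dimension zero and bounded degree have boundedly
many points.

By cell decomposition, we may assume that $V$ is the graph of a $C^1$ map over an open set $U\subseteq[-L,L]^s$ in $s$ of the coordinates.
Let $F:U\to\R^d$ be $\pi$ in these coordinates; it has bounded degree. Take $K_s$ from Lemma~\ref{lem:hyper} with $\eps/r$ in place of
$\eps$, and put
\[
 \rho=2L^{K_s}\eta,\quad U_{ij}^\pm=\{\pm\partial_iF_j\geq\rho\}.
\]
Suppose $U_{ij}^\pm\cap F^{-1}(X)$ contains a cube of side $L^{-K_s}$. Then $F$ maps an edge in direction $i$ to a path in $X$ of diameter
$\geq2\eta$. Any two coordinates of this path satisfy a nonzero polynomial relation of bounded degree, so it lies on a curve of bounded
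degree. We choose $q$ to be at least this bound and obtain a contradiction. Thus Lemma~\ref{lem:hyper} applies to
$U_{ij}^\pm\cap F^{-1}(X)$. The parts of $V$ above the resulting hypersurfaces are sets of the first kind.

On the rest $U_0$ of $U$, all $|\partial_iF_j|<\rho$. Choose a semi-algebraic $y\mapsto\xi(y)\in U_0$ with $F_j(\xi(y))=y$ for
$y\in F_j(U_0)$. Its coordinates are $C^1$ and monotone on boundedly many intervals, and there $1\leq\rho\sum_i|\xi_i'|$. Integrating, we see
that $F_j(U_0)$ consists of boundedly many intervals of total length $\leq CL\rho$. This holds for each $j$ and gives the sets of the second
kind.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count} in case (i)]
Take $q$ from Lemma~\ref{lem:pw} with $r=b+d$ and $\eps=1/20$. Let $\gamma=1$ and $\ell=N^\kappa$. We may assume $\re\theta\in[0,1]^d$. Put
\[
 X=\{\xi\in\R^d:\xi+\I\im\theta\in X_N\},\quad\pi(k,m)=\re\theta+\omega k-m.
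\]
If $k\in\Lambda_\ell$ and $g_N(\theta+\omega k)>4$, then $\pi(k,m)\in X$ for some $m\in\Z^d$ with $|m|\leq L=(b+2)\ell$. By thinness,
Lemma~\ref{lem:pw} applies with $B=N^C$ and $\eta=\E^{-N^\sigma}$. So these points are covered by $N^CL^{1/20}$ sets of diameter
$\leq L^K\E^{-N^\sigma}$, where $C$ does not depend on $\kappa$. By the Diophantine condition, points with different $k$ are at least
$c(2\ell)^{-\tau}$ apart, so each set accounts for at most one $k$. For $\kappa$ large, $N^CL^{1/20}\leq\ell^{1/10}$.
\end{proof}

\section{Elimination of frequencies: Proof of Proposition~\ref{prop:count} in case (ii)}
\label{sec:elim}

This section follows the ideas of \cite[Lemmas~1.18 and 1.20]{b07}. We give full proofs, since we need uniformity in $\lambda$ and a bound on
the Hausdorff dimension. Identify $A\in\cA$ with the vector $\alpha\in[0,1]^\beta$ of its free entries. Call an affine map $\Phi$
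\emph{$K$-expanding} if the image of each cube of side $s$ contains a cube of side $Ks$.

\begin{lemma}\label{lem:slice}
Let $Y\subseteq[0,1]^\beta\times[0,1]^s$ have degree $\leq B$, and assume that no fiber $Y_\alpha$ contains a cube of side $\eta$. For $K\geq1$
there is $\Omega\subseteq[0,1]^\beta$ of degree $\leq B^C$, containing no cube of side $B^C(K^{-1}+\eta)$, with the following property. For every
$K$-expanding $\Phi:\R^\beta\to\R^s$, the set $\{\alpha\notin\Omega:\Phi(\alpha)\in Y_\alpha\}$ contains no cube of side $2\eta$.
\end{lemma}

\begin{proof}
Let $K'=K/B^{C_2}$ with $C_2$ a large constant. If $K'<1$, take $\Omega=[0,1]^\beta$. Otherwise let $\Omega$ be the set of $\alpha$ for which there
are $\xi\in Y_\alpha$ and $\alpha'\in[0,1]^\beta$ with $|\alpha'-\alpha|\leq\eta$ and $\dist(\xi,Y_{\alpha'})>K'\eta$. Select such a $\xi=\xi(\alpha)$
semi-algebraically.

Suppose $\Omega$ contains a cube of side $a$. By (S3), on a subcube of side $a'=a/B^C$ the map $\xi$ is $C^1$ and one of two things happens. Either some
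partial derivative of a coordinate of $\xi$ has one sign and modulus $\geq K'/\beta$; then $a'\leq\beta/K'$, as $\xi$ takes values in $[0,1]^s$. Or $\xi$
is $K'$-Lipschitz; then $a'<2\eta$, since otherwise at the center $\alpha$ the point $\xi(\alpha')\in Y_{\alpha'}$ would be within $K'\eta$ of
$\xi(\alpha)$. This proves the bound on $a$.

Now suppose $\{\alpha\notin\Omega:\Phi(\alpha)\in Y_\alpha\}$ contains a cube of side $2\eta$ with center $\alpha_0$. By the definition of $\Omega$, its
image under $\Phi$ lies within $K'\eta$ of $Y_{\alpha_0}$, hence within $2K'\eta$ of $\partial Y_{\alpha_0}$. The image contains a cube of side $2K\eta$.
This contradicts (S3) if $C_2$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count} in case (ii)]
Fix $\eps\in(0,1)$. By \emph{content} we mean Hausdorff content of dimension $\beta-1+\eps$. By (S3), a subset of $[0,1]^\beta$ of degree $\leq B$ without
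a cube of side $a$ has content at most $B^Ca^\eps$.

Let $L=N^\kappa$ and $\eta=2\E^{-N^\sigma}$. The parameter $p=(\lambda,z,\theta)$, where $\theta\in\cS_N$ and $\re\theta\in[0,1]^d$, has $2d+3$ real
coordinates. Put $n=2d+4$. Define
\[
 X(\alpha,p)=\{\xi\in[0,1]^d:\theta+\xi\in X_N+\Z^d\}
\]
if this set contains no segment of length $\eta$ parallel to an axis, and $X(\alpha,p)=\emptyset$ otherwise. This is a semi-algebraic family of degree
$\leq N^C$, and the first case occurs whenever $\cR_N$ is thin. Call $k$ \emph{resonant} if $\omega k\in X(\alpha,p)+\Z^d$. Call $\alpha$ \emph{$N$-bad} if
for some $p$, every $\Lambda_\ell$ with $L^\gamma\leq\ell\leq L$ contains more than $\ell^{1/10}$ resonant sites. We will show that the $N$-bad $\alpha$ have
summable content. Below, the exponents in $N^C$ do not depend on $\kappa$.

\smallskip
\emph{Step 1: a lacunary sequence of resonances.}
Let $|k|_j$ be the maximum of $|k_i|$ over those $i$ for which $A_{ij}$ is free, and $0$ if there is no such $i$. Then $\max_j|k|_j=|k|$. For
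$J\subseteq\{1,\dots,d\}$, the map $\alpha\mapsto((\omega k)_j)_{j\in J}$ is $\min_{j\in J}|k|_j$-expanding, as its coordinates involve disjoint sets of
variables.

By Ramsey's theorem there is $n_*$ such that every coloring of the pairs from an $n_*$-element set with $2^d$ colors has a monochromatic subset of size $n+2$.
Put
\[
 C_1=2(b+d)n+1,\quad C_0=20b+(C_1+1)/\eps,\quad\gamma=C_0^{-2n_*},\quad K_i=L^{\gamma C_0^i}.
\]
Let $\alpha$ be $N$-bad, with parameter $p$. As $\#\Lambda_{K_i}\leq K_{i+1}^{1/10}$, for each even $i<2n_*$ there is a resonant $k^{(i)}$ with
$K_i<|k^{(i)}|\leq K_{i+1}$. Color the pair $i<i'$ by the nonempty set $\{j:|k^{(i')}|_j>K_{i+2}\}$. Let $i_0<\dots<i_{n+1}$ be monochromatic with color $J$,
and put $Q_l=K_{i_{l+1}+1}$ and $k^l=k^{(i_{l+1})}$. Looking at the pairs $(i_0,i_{l+1})$ and $(i_l,i_{l+1})$, we get for $1\leq l\leq n$
\be\label{eq:chain}
 |k^l|\leq Q_l,\qquad|k^l|_j\leq Q_0\ \ (j\notin J),\qquad|k^l|_j>Q_{l-1}^{C_0}\ \ (j\in J).
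\ee
There are boundedly many possibilities for $J$ and $Q_0,\dots,Q_n$, and we fix one.

Choose $m^l\in\Z^d$ with $\omega k^l-m^l\in X(\alpha,p)$. Split this vector as $(\Phi^l(\alpha),\Psi^l(\alpha))$ into its coordinates in $J$ and outside $J$,
and regard both parts as affine functions of $\alpha$. By \eqref{eq:chain}, $\Phi^l$ is $Q_{l-1}^{C_0}$-expanding, and there are at most $Q_{l-1}^{C_1}$
possibilities for $(\Psi^1,\dots,\Psi^n,\Phi^1,\dots,\Phi^{l-1})$.

\smallskip
\emph{Step 2: elimination of $p$.}
Fix $\Psi^1,\dots,\Psi^n$. Let $Z^n$ be the set of $(\alpha,\xi^1,\dots,\xi^n)$ for which there is $p$ with $(\xi^l,\Psi^l(\alpha))\in X(\alpha,p)$ for all
$l$. We claim that no fiber $Z^n_\alpha$ contains a cube of side $N^C\eta$.

Suppose it contains a cube of side $a$. Fix $j\in J$ and freeze all variables except $t_l=\xi^l_j$, $1\leq l\leq n$. Select $p=p(t)$ semi-algebraically. As $n$
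exceeds the number of coordinates of $p$, we can also select $v(t)$ in the kernel of the derivative of $p$, with $|v(t)|=1$. On a subcube of side $a'=a/N^C$, the
map $p$ is $C^1$, $v$ is continuous, and some coordinate $v_l$ is constantly $1$ or constantly $-1$. Follow an integral curve of $v$ from the center for time
$a'/2$. Along it $p$ is constant and $t_l$ sweeps out an interval of length $a'/2$. So $X(\alpha,p)$ contains an axis-parallel segment of that length, and
$a'<2\eta$. This proves the claim. By (S3), $|Z^n_\alpha|\leq N^C\eta$.

Let $\eta_1=\eta^{1/(2dn)}$. For $l=n,\dots,1$, let $Z^{l-1}$ be the set of $(\alpha,\xi^1,\dots,\xi^{l-1})$ above which the fiber of $Z^l$ contains a cube of side
$\eta_1$. Then $Z^0=\emptyset$, since $\alpha\in Z^0$ would give $|Z^n_\alpha|\geq\eta^{1/2}$ by Fubini's theorem.

\smallskip
\emph{Step 3: the content of the bad frequencies.}
Our $N$-bad $\alpha$ satisfies $(\alpha,\Phi^1(\alpha),\dots,\Phi^n(\alpha))\in Z^n$. So there is $l\geq1$ with
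\[
 (\alpha,\Phi^1(\alpha),\dots,\Phi^{l-1}(\alpha))\notin Z^{l-1},\quad
 (\alpha,\Phi^1(\alpha),\dots,\Phi^{l-1}(\alpha),\xi)\in Z^l
\]
for $\xi=\Phi^l(\alpha)$. For fixed $\Psi^1,\dots,\Psi^n,\Phi^1,\dots,\Phi^{l-1}$, these two conditions on $(\alpha,\xi)$ define a set $Y$ as in
Lemma~\ref{lem:slice}, with $\eta_1$ in place of $\eta$. Apply the lemma with $K=Q_{l-1}^{C_0}$. The set $\Omega$ does not depend on $\Phi^l$, for which there are at
most $L^{C_1}$ possibilities. Summing over all choices, the $N$-bad $\alpha$ have content at most
\[
 N^C\max_l\,Q_{l-1}^{C_1}\big(Q_{l-1}^{-C_0\eps}+L^{C_1}\eta_1^\eps\big)
 \leq N^C\big(L^{-\gamma}+L^{2C_1}\eta_1^\eps\big).
\]
Fix $\kappa\geq150/\gamma^2$ with $\gamma\kappa\geq C+2$. Then this is summable in $N$. Hence the set $\mathcal{E}_\eps$ of $\alpha$ which are $N$-bad for infinitely
many $N$ has Hausdorff dimension at most $\beta-1+\eps$, and the proposition holds for $\alpha\notin\mathcal{E}_\eps$. The exceptional set in
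Theorem~\ref{thm:general}\,(ii) is $\bigcap_{j\geq2}\mathcal{E}_{1/j}$.
\end{proof}

\end{document}
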